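\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gc}{\mathfrak{c}}
\newcommand{\gd}{\mathfrak{d}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\rbar}{\bar r}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
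\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\ulim}{ulim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Irreducibility in degree at most five]{Irreducibility of self-dual
automorphic Galois representations of degree at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Galois representations attached to a regular algebraic,
essentially self-dual cusp form on $\GL_n$ over a totally real field,
$n\le5$, are irreducible at every prime and residually irreducible at all but
finitely many, and that their monodromy Lie algebras do not depend on the
prime. These results were stated by Calegari and Gee, whose proof for $n=4,5$
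was later withdrawn. We replace potential automorphy and Iwasawa theory by one
deformation argument, which works both in characteristic zero and modulo~$l$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{}
Cuspidality is the automorphic counterpart of irreducibility, so one expects
the Galois representations attached to a cusp form to be irreducible. Let $F$
be totally real, and let $\pi$ be a regular algebraic, essentially self-dual,
cuspidal automorphic representation of $\GL_n(\A_F)$, with Galois
representations $r_\lambda(\pi)$. The expectation is a theorem of Ribet
\cite{Rib} and Taylor \cite{Tay} for $n=2$, and of Blasius and Rogawski
\cite{BR} for $n=3$. For $n\le5$, Calegari and Gee \cite{CG} stated three
results: every $r_\lambda(\pi)$ is irreducible; all but finitely many of the
reductions $\rbar_\lambda(\pi)$ are irreducible; and the monodromy Lie algebra
does not depend on $\lambda$. Their erratum withdraws the proof for $n=4,5$,
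leaving irreducibility for a set of primes of density one.

Much of the later work goes through potential automorphy, which requires the
prime to be large. It gives irreducibility for a set of positive density in
general \cite{PT}, and of density one for many $n$ \cite{FW,Dai}. For $n\le6$,
Hui \cite{Hui2} obtained irreducibility at all but finitely many $\lambda$,
and the residual statement when $F=\Q$, using Serre's conjecture. Results at
every $\lambda$ are known for $n=3$ without self-duality \cite{BH}, for
non-self-dual representations of $\GL_4$ \cite{Shav}, and under hypotheses of
type $A_1$ on the monodromy \cite{HL}. We know of no complete proof of the
statements of \cite{CG}. In this paper we prove all three, for every totally
real $F$ (Theorems \ref{thm:all}, \ref{thm:res} and~\ref{thm:lie}).

The obstacle is the one identified in the erratum. The groups $\SO_4$ and
$\SO_5$ share a maximal torus, so no identity between characteristic
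polynomials separates an irreducible five-dimensional representation from a
sum $1\oplus U$. A comparison of poles of $L$-functions shows that this is the
only obstacle. To remove it, we show that if $1\oplus U$ came from a cusp form
then $\xi^{-4}\oplus\xi U$ would be automorphic, for an unramified character
$\xi$ of a CM field with $\xi^5\ne1$. This contradicts the theorem of Jacquet
and Shalika.

There are three steps. First, we patch the cohomology of a unitary Shimura
variety. Poincar\'e duality shows that the result is a deformation of the
direct sum $1\oplus U$ itself, and not only of its trace. Second, we show that
this deformation stays reducible. If it did not, a non-zero Selmer class of
$U$ would extend in every first-order direction, and the reciprocity law
produces a direction in which no such class extends. Third, we follow the
deformation along a line of twists. If the class group has an element of large
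$l$-power order, this line returns to the original level while the nebentypus
is still very close to~$1$. The first two steps also work modulo $l$, and give
the residual theorem.

We use no result of \cite{CG} and no earlier irreducibility theorem. We also
use no potential automorphy theorem, no form of Serre's conjecture or of the
main conjecture, and no proof of oddness for a hypothetical summand. The price
is that we rely on the geometry of the Shimura varieties in which the
$r_\lambda(\pi)$ are constructed; the facts needed are stated in
Section~\ref{sec:shimura}. We claim nothing for $n\ge6$.

Several ideas are borrowed. The use of $L$-function identities follows
Ramakrishnan \cite{Ram}, and the passage from residual characters to Hecke
characters is Serre's \cite{Ser}, as in \cite{CG}. Patching with ultrafilters
near a point of characteristic zero is due to Pan \cite{Pan} and
Newton--Thorne \cite{NT}, and Lemma~\ref{lem:diag} is a version of the argument
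of \cite{NT}. Treating a sequence of primes as one prime follows Sweeting
\cite{Swe}. Lemma~\ref{lem:theta}(2) is a quantitative form of vanishing
theorems of Boyer, Caraiani--Scholze and Koshikawa (see \cite{CS,Kos}), and a
result of the same kind for quasi-split groups is in \cite{AHTW}. The
construction of extensions is Ribet's, in the form of \cite{BC1}, and the
obstruction in Lemma~\ref{lem:obstruct} is a height pairing of Bockstein type
(compare \cite{Nek}). Thorne \cite{Tho} uses a radius of approximation which is
controlled by the Galois image and not by Selmer groups, as we do in
Section~\ref{sec:all}.

\section{Preliminaries}
\subsection{}
Let $(\pi,\chi)$ be a RAESDC automorphic representation of $\GL_n(\A_F)$, with
$F$ totally real. Thus $\pi$ is regular algebraic and cuspidal,
$\pi\cong\pi^\vee\otimes\chi$, and $\chi_v(-1)$ is the same for all
$v\mid\infty$. There is a compatible system of semisimple representations
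$r_\lambda(\pi)$, indexed by the finite places $\lambda\mid l$ of a number
field, with the following properties \cite[Theorem 2.1.1, \S5.1]{BLGGT2}.
\begin{itemize}
\item It is compatible with the local Langlands correspondence at $v\nmid l$,
and at $v\mid l$ if $\pi_v$ has Iwahori-fixed vectors. The resulting
Weil--Deligne representations are pure, of a fixed weight $w$.
\item It is de Rham, and crystalline for large $l$. For each embedding of $F$
the Hodge--Tate weights are distinct, independent of $\lambda$, and symmetric
about $w/2$.
\item It preserves a non-degenerate form with multiplier
$\mu=\epsilon^{1-n}r_\lambda(\chi)$, where $\epsilon$ is the cyclotomic
character. The form is alternating if $\mu$ is odd, and symmetric otherwise
\cite{BC2}.
\end{itemize}
Irreducible means absolutely irreducible, Frobenius elements are geometric, and
$\rbar_\lambda(\pi)$ is semisimple.

\subsection{Fibres}
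Fix a non-principal ultrafilter on the positive integers. We write $\ulim$ for
the ultraproduct, and ``almost all'', applied to the terms of a sequence, refers
to this ultrafilter.

\begin{defn}
A \emph{fibre} of $\pi$ is either one of the $r_\lambda(\pi)$, or
$\ulim_i\rbar_{\lambda_i}(\pi)$ for a sequence of distinct places $\lambda_i$.
Its \emph{monodromy group} is the Zariski closure of its image.
\end{defn}

In the second case we extend each $\lambda_i$ to $\overline\Q$. The fibre is
then a semisimple representation of the ultrapower of $G_F$ over an
algebraically closed field containing $\overline\Q$. A fixed Frobenius element
has the same characteristic polynomial in every fibre, and every fibre
preserves a form of the type just described. A summand of a fibre inherits a
subset of the weights, by Hodge--Tate or Fontaine--Laffaille theory.

\begin{lem}\label{lem:fibre}
Let $\rho$ be a fibre, with monodromy group $G$.
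\begin{enumerate}
\item $G^0$ is reductive and has an element with distinct eigenvalues, and
$G/G^0$ is the Galois group of a finite extension of $F$.
\item A character occurring in a tensor construction on the restriction of
$\rho$ to a number field comes from an algebraic Hecke character.
\item The weights of any summand of $\rho$ have mean $w/2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $r_\lambda(\pi)$, parts (1) and (2) are standard; the required element
exists by Sen's theorem. Let $\rho$ be an ultraproduct. Tame inertia above $l_i$
acts through distinct products of fundamental characters, of bounded niveau and
with bounded exponents. If a fixed monomial in these has bounded order, it is
trivial for large $l_i$. So the Zariski closure of tame inertia is a torus
acting by distinct characters. By \L o\'s's theorem, the map to $G/G^0$ is an
ultraproduct of continuous homomorphisms from $G_F$. These kill tame inertia
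above $l_i$ by what we just saw, and wild inertia because $l_i$ is large. By
Hermite's theorem almost all of them coincide. This proves (1).

A character as in (2) is an ultraproduct of characters with bounded conductor
away from $l_i$ and fixed Fontaine--Laffaille weights $(n_\tau)$. For $x$ in a
fixed finite index subgroup of the units, class field theory gives
$\prod\tau(x)^{n_\tau}\equiv1$ modulo infinitely many $\lambda_i$, so this
product is $1$. There is therefore a Hecke character with these weights. After
dividing by it we are left with characters of a fixed ray class group, almost
all of which coincide.

For (3), the determinant of a summand $s$ comes from an algebraic Hecke
character of a totally real field, so it is $\epsilon^{-m}$ up to finite order.
Then $m$ is the sum of the weights of $s$, and purity gives $2m=w\dim s$.
\end{proof}

\subsection{$L$-functions}\label{sec:L}
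All $L$-functions are partial. By \cite{JS}, the cuspidal constituents of an
isobaric representation are determined by its Satake parameters outside any
finite set. For unitary cuspidal $\Pi,\Pi'$, the function $L(s,\Pi\times\Pi')$
has a simple pole at $s=1$ if $\Pi'\cong\Pi^\vee$, and is finite and non-zero
there otherwise. The unitary twists of $L(s,\Pi,\wedge^2)$ and
$L(s,\Pi,\Sym^2)$ do not vanish at $s=1$ \cite{Sha}.

In particular, let $\Pi$ be self-dual and cuspidal on $\GL_5$, and let $\delta$
be a unitary character with $\delta^5\neq1$. Then
$\Pi\otimes\delta\not\cong\Pi$, so the twists by $\delta$ of the $L$-functions
of $1$, $\Pi$, $\wedge^2\Pi$ and $\Sym^2\Pi$ are all finite and non-zero at
$s=1$.

\section{Reduction to $\SO_4\subset\SO_5$}
\subsection{}
In this section we isolate the one case that $L$-functions do not settle. If
$n=5$, then after twisting by $\chi^2\omega_\pi^{-1}$ the representation $\pi$
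is self-dual with trivial central character. We then call it
\emph{normalised}, and replace $r_\lambda(\pi)$ by its Tate twist
$r_\lambda:G_F\to\SO_5$ of weight zero.

\begin{prop}\label{prop:five}
If $\pi$ is normalised, the monodromy group of any fibre is $\SO_5$, or $\PGL_2$
acting by $\Sym^4$, or $\SO_4$.
\end{prop}
\begin{proof}
Let $\rho$ be the fibre and $G$ its monodromy group. Suppose that the connected
centre of $G^0$ is non-trivial. The group $G$ acts on it through a subquotient
of the Weyl group of $\SO_5$, which is a $2$-group. After a tower of quadratic
extensions, over which $\pi$ stays cuspidal \cite{AC}, the image of $\rho$
therefore lies in a Levi subgroup $\SO_2\times\SO_3$ or $\GL_2$ whose basic
character $\delta$ has infinite order on it. By Lemma~\ref{lem:fibre} and
purity, $\delta$ is a unitary Hecke character. Writing
$\rho=u+\delta+\delta^{-1}$ in the first case and $\rho=1+u+u^\vee$ with
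$\det u=\delta$ in the second, one finds respectively
\begin{align*}
\wedge^2\rho&=1+(\rho-\delta-\delta^{-1})(1+\delta+\delta^{-1}),\\
\Sym^2\rho&=1+\rho+(\wedge^2\rho-\rho-\delta-\delta^{-1})(1+\delta+\delta^{-1}).
\end{align*}
Twist by $\delta^{-2}$ and take $L$-functions. The zeta function occurs exactly
once, and every other factor is finite and non-zero at $s=1$ by \S\ref{sec:L}.
This is absurd.

So $G^0$ is semisimple. The three groups listed are the only connected
semisimple subgroups of $\SO_5$ having an element with distinct eigenvalues, and
the first two are their own normalisers. The remaining possibility is
$\rho=\eta+U$, with $\eta=\det U$ of order two. Then
$1+\rho+\wedge^2\rho=(1+\eta)(1+U)+\wedge^2U$ is unchanged on twisting by
$\eta$. Its $L$-function has a pole at $s=1$ and that of its twist does not, a
contradiction.
\end{proof}

\begin{prop}\label{prop:four}
If $n\le4$, then one of the following holds.
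\begin{enumerate}
\item Every fibre of $\pi$ is irreducible, and no monodromy Lie algebra contains
$\mathfrak{sp}_4$.
\item $n=4$, the form is alternating, and
$\wedge^2r_\lambda(\pi)\otimes\mu^{-1}=1\oplus r_\lambda$, where $r_\lambda$ is
attached to a normalised RAESDC representation $\pi_5$ of $\GL_5(\A_F)$. A fibre
of $\pi$ is irreducible if the corresponding fibre of $\pi_5$ is.
\end{enumerate}
\end{prop}
\begin{proof}
A reducible fibre cannot be a sum of characters and of planes induced from
characters. Indeed such summands are automorphic by Lemma~\ref{lem:fibre},
whereas $\pi$ is cuspidal. An irreducible orthogonal plane is induced from a
character, so this settles $n\le3$.

Let $n=4$. By Lemma~\ref{lem:fibre}(3), a reducible fibre is the sum of two
irreducible planes, whose sets of weights are disjoint and each symmetric about
$w/2$. Neither duality nor a finite order twist can exchange the planes. If the
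form is symmetric, or if $\pi$ has a quadratic self-twist, both planes are thus
induced from characters. So (1) holds in these cases.

Assume that the form is alternating and that $\pi$ has no quadratic self-twist.
One of $L(s,\pi,\wedge^2\otimes\chi^{-1})$ and $L(s,\pi,\Sym^2\otimes\chi^{-1})$
has a pole at $s=1$. If the second did, $\pi$ would be a transfer from a
quasi-split $\mathrm{GSpin}_4$, compatibly with archimedean parameters
\cite{AS,HS}, and these parameters would be orthogonal with multiplier $\chi_v$.
They are not: as $\mu$ is odd, each is a sum of two distinct irreducible planes
of determinant $\chi_v$. Hence Kim's lift \cite{Kim} has the form
$\wedge^2\pi\otimes\chi^{-1}=1\boxplus\pi_5$, where $\pi_5$ is a regular
algebraic, self-dual isobaric sum of unitary cusp forms.

If $\pi_5$ is not cuspidal, it has a constituent $\pi'$ of degree at most two,
which is self-dual by regularity. If $\pi'$ is a character, it is non-trivial
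because the pole is simple. The pole of
$L(s,\pi,\wedge^2\otimes\chi^{-1}\pi')$ then makes $\pi'$ a quadratic self-twist
of $\pi$. If $\pi'$ has degree two, its central character is the sign character
at infinity, so it is induced from a character $\psi$ of infinite order of a
quadratic extension $F'$. The base change $\pi_{F'}$ is cuspidal, and the same
argument gives $\pi_{F'}\cong\pi_{F'}\otimes\psi$, which is impossible. So
$\pi_5$ is cuspidal. Finally, the exterior square of a sum of two planes contains
two characters, which proves the last assertion of (2).
\end{proof}

\section{Shimura varieties}\label{sec:shimura}
\subsection{}\label{sec:setup}
Until the end of Section~\ref{sec:def} we suppose that $\pi$ is normalised and
has a fibre with monodromy group $\SO_4$. There are two cases.
\begin{itemize}
\item[I.] The fibre is $r_\lambda$.
\item[II.] The fibre is an ultraproduct. Then $\lambda$ denotes a term of the
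sequence, and all assertions are made for almost all terms. The choices made in
this section are independent of $\lambda$.
\end{itemize}
Let $E/\Q_l$ be a sufficiently large finite extension, with integers $\cO$; in
particular $E$ contains all eigenvalues of $r_\lambda$. Put $A=E$ in Case I and
$A=\cO$ in Case II, and let $k$ be the residue field of $A$. Over $k$ the
semisimplification of $r_\lambda$ is $1\oplus U$, with $U:G_F\to\SO_4(k)$.

The representation $1\oplus U$ has no self-twist over any fixed number field, so
$\pi$ stays cuspidal under solvable base change. We may therefore assume that
every $\pi_v$ has Iwahori-fixed vectors. Let $K_0$ be any imaginary quadratic
field in which the following primes split: $2$, those at which $F$ or $\pi$
ramifies, and in Case I also $l$. Let $-d$ be its discriminant. Choose large
primes $p_1\equiv-1\pmod{4d}$ and $p_2$, with $p_2\equiv-1\pmod{4p_1}$ and
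$p_2\equiv1\pmod d$. Put $K=FK_0(\sqrt{-p_1},\sqrt{-p_2})$, which has degree at
most $8$ over $F$, and replace $F$ by the maximal real subfield of $K$. Every
prime ramified in $K$ now splits in an imaginary quadratic subfield, so the
running hypotheses of \cite{Shi1} hold. Fix a complex conjugation $c\in G_F$.

\subsection{The variety}\label{sec:variety}
Let $\mathbf U$ be a unitary group in five variables for $K/F$, of signature
$(1,4)$ at one real place and definite at the others. Let $\mathbf G$ be the
group of similitudes with rational multiplier $\nu$, and $\mathbf Z$ its centre.
The central element $\det(g)\nu(g)^{-2}$ has multiplier $\nu(g)$, so
$\mathbf G=\mathbf Z\mathbf U$ on points. Take a level $\cK$ which is Iwahori at
the primes below the ramification of $\pi$, small at one auxiliary prime so that
$\cK$ is neat, and maximal elsewhere. The Shimura variety $X$ is smooth and
projective of dimension $4$ over $K$. Let $\cV$ be the $\cO$-local system given
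by the weight of $\pi$, trivial on $\mathbf Z$ and Tate twisted by $2$. Cohomology
is always geometric.

At a place $w\mid p$ of $K$ of degree one where the level is maximal, let
$\mathsf T_i$ be the Hecke operator for $\GL_5(K_w)$ that sums over the
overlattices with quotient $\F_p^i$. Put
\[
\mathsf P_5(t)=\sum_{i=0}^5(-1)^ip^{i(i-1)/2}\mathsf T_it^i,\qquad
P_w(t)=t^5\,\mathsf P_5(1/p^2t).
\]
We use the following facts. The first two also apply at the deeper levels
introduced in Section~\ref{sec:patch}.
\begin{enumerate}
\item[(a)] $X$ has good reduction at the primes where the Shimura datum and the
level are unramified. At a place $w$ above a prime split in $K_0$, it has a
projective model which is smooth if the level at $w$ is maximal and strictly
semistable if it is Iwahori. The sheaf $\cV$ is cut out of a power of the
universal abelian scheme by algebraic correspondences \cite{HT,TY,Shi1}.
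\item[(b)] Every irreducible representation $\sigma'$ of $\mathbf G(\A_f)$ in the
cohomology has an isobaric base change to $K$ \cite{Shi2}. Hence there is a
semisimple $r_{\sigma'}:G_K\to\GL_5(\overline E)$, attached to an isobaric
representation, with $r_{\sigma'}^c\cong r_{\sigma'}^\vee$ and Frobenius
polynomials $P_w$. Above the primes $p\ne l$ split in $K_0$ it satisfies
local-global compatibility up to semisimplification.
\item[(c)] Let $\mathcal R$ be the set of those $\sigma'$ which are unramified
wherever $K/\Q$ and $\pi$ are, and have base change $1\otimes\pi_K$. They occur
only in degree $4$. The sum of their multiplicity spaces has semisimplification
$r_\lambda|_{G_K}^{\oplus m}$, where
$m=|\ker^1(\Q,\mathbf G)|\,\tau(\mathbf G)$
(\cite[Corollaries 6.5, 6.8]{Shi1}; see \cite[\S3.1]{BLGGT1}).
\end{enumerate}
By \cite{Kot}, $m=|\pi_0(Z(\widehat{\mathbf G})^{G_\Q})|\le2$. Since
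$\mathbf G=\mathbf Z\mathbf U$, a member of $\mathcal R$ is determined by its
central character. This character is trivial on $\A_{K_0}^\times$ and on the
ideles of norm one over $F$, so it is $1$ or $\eta_0\circ\nu$, where $\eta_0$ is
the character of $K_0/\Q$. The latter is non-trivial on $\mathbf Z$, as one sees
at a prime ramified in $K_0$. Twisting by it preserves $\mathcal R$, and
preserves multiplicity spaces because $\eta_0|_{G_K}=1$. So $\mathcal R$ has
exactly two members. We write $\sigma$ for the one with trivial central
character. Its multiplicity space has semisimplification $r_\lambda|_{G_K}$, and
$\sigma\cong\sigma^\vee$ because $\pi$ is self-dual.

\begin{lem}\label{lem:theta}
At any neat level, let $w\mid p$ be as above, with $p\neq l$.
\begin{enumerate}
\item $P_w(\Frob_w)=0$ on the $\mathbf Z(\A_f)$-invariants of
$H^*(X,\cV)\otimes E$.
\item Suppose that $p$ splits completely in $K$, and let
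$\theta=\prod_{i\ne j}(a_i-pa_j)$, where the $a_i$ are the roots of $P_w$. Then
the Hecke operator $\theta$ kills $H^i(X,\mathcal F)$ for $i\neq4$, whenever
$\mathcal F$ is attached to a continuous action of the prime-to-$p$ level on a
finitely generated $\cO$-module.
\end{enumerate}
\end{lem}
\begin{proof}
We work on the special fibre at $w$. The $w$-divisible group $\mathscr B$ of the
universal abelian scheme has dimension one and height five. Up to the action of
$\mathbf Z$, the operator $\mathsf T_i$ is the finite flat correspondence that
divides by the subgroups of order $p^i$ in $\mathscr B[p]$. The Frobenius
correspondence $\mathsf F$, which acts as $p^2\Frob_w$ on $H^*(X,\cV)$, divides by
the connected subgroup of order $p$. A homogeneous polynomial of degree $j$ in
these operators acts through a cohomological correspondence on the finite
$X$-scheme of subgroups of order $p^j$. That correspondence is a map of sheaves,
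so it vanishes if its stalks do. Its stalk at $x$ attaches to each subgroup of
$\mathscr B_x$ an integer, found by counting the subgroups of a lift to
characteristic zero that specialise to it.

Suppose that $\mathscr B_x^0$ has height $h\geq1$. A subgroup of $\mathscr B_x$ is
determined by the order of its connected part and by its \'etale part $C$, and
the count is the constant term homomorphism to
$\Z[\mathsf F]\otimes(\text{Hecke algebra of }\GL_{5-h})$. Once a subgroup of the
connected part of the lift is chosen, there are $|C|^h$ ways to lift $C$. By
Tamagawa's identity $\mathsf P_5(t)^{-1}$ is the generating series of all
subgroups, so
\[
\mathsf P_5(t)\longmapsto
(1-\mathsf Ft)(1-p\mathsf Ft)\cdots(1-p^{h-1}\mathsf Ft)\,\mathsf P_{5-h}(p^ht).
\]
The first factor gives (1), which is the congruence relation of Eichler and
Shimura. The first two factors show that $\theta$ kills the cohomology of the
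non-ordinary locus, where $h\ge2$. The ordinary locus is affine, since the Hasse
invariant is a section of an ample bundle. By Artin's vanishing theorem,
$H^i(X,\mathcal F)$ injects into the cohomology of the non-ordinary locus for
$i<4$. This proves (2) for finite $\mathcal F$ and $i<4$. The case $i>4$ follows
by duality, as the adjoint of $\theta$ is a unit times $\theta$. Now pass to the
limit.
\end{proof}

Fix $p$ and $\theta$ as in (2), with $\sigma$ unramified at $p$. By purity,
$\theta$ is non-zero on $\sigma$. The group $\mathbf Z(\A_f)$ acts on the
cohomology through a finite quotient $C$; let $N_C$ be the sum of its elements.

\begin{prop}\label{prop:W}
There is an integral Hecke operator $e=e_0\theta^2N_C$, with $e_0$ supported away
from $p$, which acts on $H^*(X,\cV)\otimes A$ as a unit times a projector. Its
image $W$ is free of rank five, the semisimplification of $W\otimes E$ is
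$r_\lambda|_{G_K}$, and $W\otimes k$ is the direct sum $1\oplus U$.
\end{prop}
\begin{proof}
Over a large number field, Betti cohomology is a semisimple module for the Hecke
algebra of level $\cK$. No other constituent agrees with $\sigma$ away from $p$,
by (b) and \cite{JS}. So some $e_0$ acts as a projector of rank one on
$\sigma^{\cK}$ and kills the other constituents. In Case I we scale it to be
integral. In Case II it is integral, the cohomology is torsion-free, and the
eigenvalue of $\theta^2N_C$ is a unit, because $l$ is large.

As $\sigma\cong\sigma^\vee$, the Poincar\'e pairing is non-degenerate on the
$\sigma$-part. For a suitable Hecke operator $e'$, the Galois-equivariant pairing
$\langle x,e'y\rangle$ is then non-degenerate on the image of $e_0$. It is defined
over the number field, so it is perfect over $A$ in both cases. Thus $W\otimes k$
is self-dual, with constituents $1$ and $U$. The constituent $1$ is a submodule or
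a quotient, hence both, and so it is a direct summand.
\end{proof}

Let $S$ be any finite set of primes containing $l$, the primes at which the above
data ramify, and the support of $e$. We also write $S$ for the finite places above
them. In Case II the set $S\smallsetminus\{l\}$ is fixed.

\begin{lem}\label{lem:local}
If $w\in S$ and $w\nmid l$, then $H^0(K_w,(1\oplus U)^{\otimes2}(1))=0$.
\end{lem}
\begin{proof}
In Case I this follows from purity. So it does in Case II if $\pi$ is unramified
at $w$, since the Frobenius eigenvalues are fixed Weil numbers of weight zero.

In the remaining case $X$ has strictly semistable reduction at $w$. The Hecke
eigenvalues of $\sigma$ occur in the rational cohomology of each closed stratum
only in its middle degree (\cite{TY}, carried over to these varieties in
\cite[\S7]{Shi1} and \cite{BLGGT1}). Choose a spherical Hecke operator which is
non-zero on $\sigma$ and nilpotent in the other degrees. By (a) and \cite{KM}, its
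characteristic polynomials on the cohomology of the strata, and those of
Frobenius, are independent of $\lambda$. By \cite{Gab} this cohomology is
torsion-free for large $l$.

After inverting the operator, the weight spectral sequence \cite{Sai} with
coefficients $\cV\otimes k$ is therefore concentrated in total degree $4$. So its
abutment has a filtration on which the $i$th power of the monodromy operator
induces $\mathrm{gr}_i\cong\mathrm{gr}_{-i}$, and the Frobenius eigenvalues on
$\mathrm{gr}_i$ are reductions of fixed Weil numbers of weight $i$. As $l$ is
large, the same holds for the tensor square of the abutment. The inertia
invariants of this tensor square lie in weights at most $0$, so they do not have
the eigenvalue $\mathbf Nw$, of weight $2$. Finally, $W\otimes k$ is a summand of
the abutment.
\end{proof}

\section{Patching}\label{sec:patch}
\subsection{}
In this section we deform $W$. Let $\Gamma=G_{F,S}$, and let $\Gamma_K$ be the
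subgroup fixing $K$. Call $g\in\Gamma_K$ \emph{regular} if it has distinct
eigenvalues on $1\oplus U$, and \emph{admissible} if also $\epsilon(g)=1$ in
$\Z_l^\times$.

Let $Q$ be a finite set indexing admissible elements $\phi_q$, with eigenvalues
$\alpha_{q,0}=1,\alpha_{q,1},\dots,\alpha_{q,4}$. For each $N$, choose by
Chebotarev's theorem a set $Q_N$ of places $q_N$ of $K$ of degree one, above
distinct primes outside $S$ that are $1$ modulo $l^N$, with Frobenius lifts
$\phi_{q,N}$ tending to $\phi_q$ in $\Gamma$. Let $\tau_{q,N}$ be an element of
inertia at $q_N$ mapping to a fixed generator of $\Z_l(1)$.

Consider sequences of continuous homomorphisms $f_N$ from $G_F$ to a fixed finite
group, where $f_N$ is unramified outside $S\cup Q_N$ and inertia at $Q_N$ has
image an $l$-group. Each sequence defines a homomorphism $\ulim f_N$ on
$\prod_NG_F$. Let $\cG$ be the profinite completion of $\prod_NG_F$ with respect
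to these. It surjects onto $\Gamma$, and we write $\cG_K$ for the preimage of
$\Gamma_K$. The sequences $(\phi_{q,N})$ and $(\tau_{q,N})$ give commuting elements
$\phi_q,\tau_q\in\cG_K$, and by Hermite's theorem the $\tau_q$ generate
$\ker(\cG\to\Gamma)$ as a closed normal subgroup. Constant sequences give
continuous maps $G_{F_v}\to\cG$, because $G_{F_v}$ has finitely many open
subgroups of each index.

\begin{lem}\label{lem:recip}
For a suitable identification of the vector spaces $k(1)$ and $k$, every
continuous $2$-cocycle $\omega$ on $\cG$ with values in $k(1)$ satisfies
\[
\sum_{v\in S}\mathrm{inv}_v(\omega)+
\sum_{q\in Q}\bigl(\omega(\tau_q,\phi_q)-\omega(\phi_q,\tau_q)\bigr)=0.
\]
\end{lem}
\begin{proof}
In Case I, scale $\omega$ to be integral and reduce it modulo a power of $l$. In
both cases it now comes from a finite quotient of $\cG$. For almost all $N$ it
therefore gives a class on $G_F$, unramified outside $S\cup Q_N$, whose local
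invariants sum to zero. At $q_N$ the class is inflated from the abelian quotient
$\widehat\Z\times\Z/l^N$ generated by $\phi_{q,N}$ and $\tau_{q,N}$. For large $N$
its invariant is the displayed difference, by the formula for the tame symbol.
The real places contribute elements killed by $2$, which vanish in the limit.
\end{proof}

\subsection{Finite level}
Let $X_0(Q_N)$ be the variety with Iwahori level at $Q_N$. Let
$X_1(Q_N)\to X_0(Q_N)$ be the cover whose group $\Delta_N$ is the product over $q$
of $\bigl((\F_{q_N}^\times)^5/\text{scalars}\bigr)\otimes\Z/l^N$. The centre still
acts through $C$. Let $L_N$ be the quotient of $H^4(X_1(Q_N),\cV)^C$ by its
torsion.

For $g\in G_K$, let $P_g$ be the polynomial acting on the $\sigma'$-part of
$L_N\otimes\overline E$ as the characteristic polynomial of $r_{\sigma'}(g)$. By
Chebotarev's theorem its coefficients are integral Hecke operators away from
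$S\cup Q_N$, and Lemma~\ref{lem:theta}(1) and (b) give
\begin{equation}\label{eq:CH}
P_g(g)=0,\qquad P_g(0)=-1,\qquad P_{cg^{-1}c}=P_g.
\end{equation}
The diagonal torus at $q_N$ gives commuting Hecke operators $x_{q,i}$ and diamond
operators $d_{q,i}$, for $0\le i\le4$. They may be normalised so that local-global
compatibility reads
\begin{equation}\label{eq:LG}
P_{\phi_{q,N}}(t)=\prod_i(t-x_{q,i}),\qquad
P_{\phi_{q,N}\tau_{q,N}}(t)=\prod_i(t-x_{q,i}d_{q,i})
\end{equation}
(see \cite[\S2.2]{ACC}). Here $\prod_id_{q,i}=1$, and the $d_{q,i}$ with $i\geq1$
form a basis of $\Delta_N$. Put
\[
\Lambda=\cO[[u_{q,i}]],\qquad R=A[[u_{q,i}]],\qquad \ga=(u_{q,i})
\qquad(q\in Q,\ 1\le i\le4),
\]
and map $\Lambda$ onto $\cO[\Delta_N]$ by $1+u_{q,i}\mapsto d_{q,i}$.

For a finitely generated $\cO[\Delta_N]$-module $M$, write
$H^i_N(M)=H^i(X_0(Q_N),\cV\otimes M)$. The Galois group and all our Hecke
operators act on it, functorially in $M$. Suppose that $M$ is a quotient of
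$\cO[\Delta_N]$. By Lemma~\ref{lem:theta}(2), $\theta$ kills the cokernel of
$H_N^4(\cO[\Delta_N])\to H_N^4(M)$, and also the torsion of the source. Therefore
\begin{equation}\label{eq:subq}
eH^4_N(M)\text{ is a Galois- and Hecke-equivariant subquotient of }L_N.
\end{equation}

For $m\le N$, the Iwahori--Hecke algebra at $Q_N$ over $\cO/l^m$ is the group
algebra of $(\Z^5)^Q\rtimes\mathfrak S$, where $\mathfrak S=S_5^Q$ and the
$x_{q,i}$ are the standard generators of the lattice. Let
$\iota:H^4(X,\cV/l^m)\to H^4_N(\cO/l^m)$ be pull-back, and $\iota'$ the trace. Then
$\iota'\iota=|\mathfrak S|$ and $\iota\iota'=\sum_{s\in\mathfrak S}s$. Put
$D=\prod_q\prod_{i<j}(x_{q,i}-x_{q,j})$, and expand
$\prod_q\prod_{i<j}(x_{q,i}\otimes1-1\otimes x_{q,j})=\sum_r a_r\otimes b_r$. The sum
$\sum_r a_r\,s(b_r)$ is $D$ for $s=1$ and is zero otherwise, so
\begin{equation}\label{eq:D}
D=\sum_r a_r\,\iota\iota'\,b_r\quad\text{on }H^4_N(\cO/l^m).
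\end{equation}
In particular the image of $D$ has a bounded number of generators.

\subsection{The limit}
For a countably based profinite $\Lambda$-module $M$, put
\[
\cH^i(M)=\varprojlim_{M'}\ \ulim_N H^i_N(M'),\qquad \cH=\cH^4,
\]
where $M'$ runs over the finite quotients of $M$. These functors have long exact
sequences. Indeed, ultraproducts are exact, and a countable inverse system of
non-empty ultraproducts of sets, with transition maps defined termwise, has a
non-empty limit: for each $N$ choose an element at the deepest stage $\le N$ that
is available, and take its images. One applies this to sets of preimages.

Let $\gn\subset A[e,x_{q,i}]$ be the maximal ideal at which $x_{q,i}=\alpha_{q,i}$
and $e$ takes its eigenvalue on $W\otimes k$. Write $\cH(M)_\gn$ for the
localisation of $\cH(M)\otimes_\cO A$. Neither $e$ nor $D$ lies in $\gn$.

\begin{prop}\label{prop:family}
There is a free $R$-module $H$ of rank five, with a continuous action $\rho$ of
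$\cG_K$ and a commuting action of the Hecke operators, with the following
properties.
\begin{enumerate}
\item If $M$ is a finitely generated $\Lambda/\ga^j$-module, then
$\cH(M)_\gn=H\otimes_\Lambda M$, and the image of $\cH(M)$ in it is finitely
generated over $\cO$.
\item $H/\ga H=W$. More generally, setting $u_{q,i}=0$ for $q\notin Q'$ gives the
module attached to a subset $Q'\subset Q$.
\item Above $l$, the quotients of $H$ of finite length are de Rham in Case I, and
Fontaine--Laffaille with bounded weights in Case II.
\item The relations \eqref{eq:CH} and \eqref{eq:LG} hold on $H$, for sequences
$g\in\prod_NG_K$. On $W$, the polynomial $P_g$ is the characteristic polynomial
of $g$.
\end{enumerate}
\end{prop}
\begin{proof}
The order of $\mathfrak S$ is invertible in $A$, so the $\mathfrak S$-invariants of
$\cH(\cO)\otimes A$ are $H^4(X,\cV)\otimes A$. After inverting $D^2$, the ring
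$B=A[x_{q,i}^{\pm1}]$ is Galois over $B^{\mathfrak S}$, and Galois descent identifies
$\cH(\cO)\otimes A$ with $B\otimes_{B^{\mathfrak S}}(H^4(X,\cV)\otimes A)$. The ring
$B^{\mathfrak S}$ acts on $W$ through the characteristic polynomials of the
$\phi_q$, and $\gn$ selects one ordering of their roots. Hence $\iota$ identifies
$W$ with $\cH(\cO)_\gn$.

Since $e$ kills $\cH^i$ for $i\ne4$, the functor $\cH(-)_\gn$ is exact. So
$H^{(j)}=\cH(\Lambda/\ga^j)_\gn$ is flat over $R/\ga^j$ with reduction $W$, and is
therefore free of rank five. Put $H=\varprojlim H^{(j)}$. This gives the first part
of (1). It also gives (2), because pull-back from $Q'$ to $Q$ is an isomorphism
modulo $\ga$.

Fix $j$, and put $M=\Lambda/\ga^j$ and $f=(eD)^j$. Filter $M$ by powers of $\ga$ and
apply \eqref{eq:D}. We see that the number of generators of $fH^4_N(M/l^m)$ over
$\cO$ is bounded independently of $m$ and of large $N$. So
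$P=\varprojlim_mf\cH(M/l^m)$ is finitely generated over $\cO$, and by
\eqref{eq:subq} each $P/l^m$ is a subquotient of $L_N$ for almost all $N$. As
$f\cH(M)\subset P\subset\cH(M)$, the module $H^{(j)}$ is a direct summand of
$P\otimes A$. This proves the rest of (1), and (4).

By (a), $L_N$ is unramified outside $S$, $Q_N$ and its conjugate. Inertia at these
last places acts trivially on $W$, hence through a pro-$l$ group on $H^{(j)}$. So
the action factors continuously through $\cG_K$. Finally, by (a), $L_N\otimes E$ is
semistable above $l$ with bounded weights, and is crystalline in Case II. This gives
(3) in Case II. In Case I we use Liu's theorem \cite{Liu}: a lattice is semistable
if all its reductions modulo $l^m$ are subquotients of lattices in semistable
representations with weights in a fixed interval.
\end{proof}

\section{Deformations of a reducible representation}\label{sec:def}
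\subsection{}
In this section we show that $H$ is reducible. Let $\gm$ be the maximal ideal of
$R$. By Proposition~\ref{prop:W}, the $R$-algebra spanned by $\rho(\cG_K)$ has image
$k\times M_4(k)$ in $\End(H/\gm H)$. Lift the two idempotents and apply Nakayama's
lemma. We obtain $H=H_0\oplus H_1$, with summands of ranks $1$ and $4$, in which
this algebra is
\[
\begin{pmatrix}R&M_{1\times4}(\gc)\\ M_{4\times1}(\gb)&M_4(R)\end{pmatrix}
\]
for ideals $\gb,\gc\subset\gm$. It is essential that \emph{both} ideals lie in
$\gm$, and this is where the semisimplicity of $W\otimes k$ is used.

\begin{thm}\label{thm:red}
For every $Q$ we have $\gb=0$.
\end{thm}

Modulo $\gb\gc\subset\gm^2$, the diagonal blocks of $\rho$ are representations
$\psi$ and $U_R$, deforming $1$ and $U$. The Hecke operators commute with the algebra
above, so they act by scalars on each of $H_0$ and $H_1$. If $g$ is regular, then by
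\eqref{eq:CH} and Hensel's lemma the eigenvalues of $U_R(g)$ are the roots of
$P_g|_{H_1}$ that lift the eigenvalues of $U(g)$, and similarly for $\psi$. From
\eqref{eq:CH} and \eqref{eq:LG} we deduce, modulo $\gb\gc$ and for regular $g$,
\begin{gather}
P_g(t)|_{H_1}=\det(t-U_R(g))\,\bigl(t-\det U_R(g)^{-1}\bigr),\label{eq:P}\\
\tr U_R(cg^{-1}c)=\tr U_R(g),\qquad\psi(cg^{-1}c)=\psi(g),\label{eq:pol}\\
U_R(\tau_q)=\mathrm{diag}(1+u_{q,i}),\qquad
\psi(\tau_q)=\textstyle\prod_i(1+u_{q,i})^{-1}.\label{eq:tau}
\end{gather}
The last line is written in an eigenbasis for $\phi_q$.

\subsection{Selmer groups}
Write $Y^*$ for the adjoint of $Y\in\End(U)$ under the quadratic form. Let
$\gh=\End(U)$ and $\gp=U\oplus U$, with the natural action of $\Gamma_K$, and let
$g\in\Gamma\smallsetminus\Gamma_K$ act by $Y\mapsto-gY^*g^{-1}$ and
$(a,b)\mapsto(gb,ga)$. Thus $\gp$ is induced from $U|_{\Gamma_K}$. It is the sum of the
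modules $U_\pm=\{(a,\pm a)\}$, which are $U$ and its twist by the character of $K/F$.
The action $Y(a,b)=(Ya,-Y^*b)$ of $\gh$ on $\gp$ is $\Gamma$-equivariant. The trace
form and the quadratic form make $\gh$ and $\gp$ self-dual. Let $\cN\subset\Gamma_K$ be
the common kernel of $U$ and $\epsilon$.

\begin{lem}\label{lem:image}
\begin{enumerate}
\item The $U(\phi)$ with $\phi$ admissible span $\End(U)$. The four modules
$U_\pm$, $U_\pm(1)$ are irreducible and pairwise non-isomorphic.
\item $H^1(U(\Gamma_K),\gh)=0$, and $H^1(\Gamma/\cN,V)=0$ for
$V=\gh(1),\gp,\gp(1)$.
\end{enumerate}
\end{lem}
\begin{proof}
In the fibre, the commutator subgroup of $\Gamma_K$ is Zariski dense in $\SO_4$, and
so is its subset of regular elements. This gives the spanning statement, using \L
o\'s's theorem in Case II. The rest of (1) follows from this and from
$\epsilon^4\ne1$ on $\Gamma_K$. In particular none of the modules $V$ has invariants.

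In Case I, the $\Q_l$-Lie algebra of $U(\Gamma)$ acts semisimply and its centre
consists of scalars in $\mathfrak{so}_4$, so it is semisimple. That of $\Gamma/\cN$ is
reductive and acts semisimply on $V$, without invariants. Part (2) follows by comparison
with Lie algebra cohomology. In Case II, $\Gamma/\cN$ is an extension, by a central
pro-$l$ group, of a finite group with a faithful semisimple representation of bounded
degree. The central group contributes nothing, since $V$ has no invariants. For the
finite group and for $U(\Gamma_K)$ we use \cite[Theorem A]{Gur}: a finite subgroup of
$\GL_d(k)$ with no non-trivial normal $l$-subgroup acts semisimply if $d\le l-2$.
\end{proof}

For $V=\gh$ or $\gp$ and $v\in S$, define $\cL_v\subset H^1(F_v,V)$ as follows. If
$v\nmid l$ it is the whole group. If $v\mid l$ it consists of the de Rham classes in
Case I and the Fontaine--Laffaille classes in Case II. Let
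$\Sel(V)\subset H^1(\Gamma,V)$ be the Selmer group, and
$\Sel^*(V)\subset H^1(\Gamma,V(1))$ the dual Selmer group.

For $v\nmid l$ we have $\dim\cL_v=\dim H^0(F_v,V)$ by Lemma~\ref{lem:local}. For
$v\mid l$, purity gives $H^1_g=H^1_f$ in Case I. So in both cases the differences
$\dim\cL_v-\dim H^0(F_v,V)$ sum over $v\mid l$ to the total number of negative weights
\cite[\S\S3,4]{BK}. This is $6[F:\Q]$ for $\gh$ and $4[F:\Q]$ for $\gp$. The invariants
of a complex conjugation have dimension $6$ on $\gh$, where they form an orthogonal Lie
algebra, and $4$ on $\gp$. There are no global invariants, so the Greenberg--Wiles
formula gives
\begin{equation}\label{eq:Euler}
\dim\Sel(V)=\dim\Sel^*(V).
\end{equation}

For a cocycle $\kappa$ on $\cG_K$ with values in $\gh$, let $U_\kappa$ be the deformation
$(1+\ve\kappa)U$ over $k[\ve]$, where $\ve^2=0$.

\begin{lem}\label{lem:extend}
If $\tr U_\kappa(cg^{-1}c)=\tr U_\kappa(g)$ for all regular $g$, then the class of $\kappa$
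extends to $\cG$.
\end{lem}
\begin{proof}
The cocycle $b=\kappa-c\kappa$ satisfies $\tr(b(g)U(g))=0$ for regular $g$. Replace $g$ by
$\gamma g$ with $U(\gamma)=1$. Lemma~\ref{lem:image}(1) gives $b(\gamma)=0$, so $b$ is a
coboundary by Lemma~\ref{lem:image}(2). The class of $\kappa$ is thus invariant under $c$,
and $2$ is invertible in $k$.
\end{proof}

Suppose that we are given elements $Y_q\in\gh$ commuting with $U(\phi_q)$. By
\eqref{eq:tau}, and since $5\in k^\times$, there is a unique local $A$-algebra map
$R\to k[\ve]$ along which $\tau_q$ acts on $U_R\otimes\psi^{-1}$ as $1+\ve Y_q$. The
specialised blocks are subquotients of $H/\gm^2H$. By \eqref{eq:pol},
Lemma~\ref{lem:extend} and Proposition~\ref{prop:family}(3), the specialisation of
$U_R\otimes\psi^{-1}$ is $U_\kappa$ for a cocycle $\kappa$ on $\cG$ with
$\kappa(\tau_q)=Y_q$ and local classes $\kappa_v\in\cL_v$. We call $\kappa$ the
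\emph{direction} defined by the $Y_q$. For $b\in H^1(\Gamma,\gh(1))$,
Lemma~\ref{lem:recip} applied to $\kappa\cup b$ gives
\begin{equation}\label{eq:first}
\sum_{v\in S}\langle\kappa_v,b_v\rangle+\sum_{q\in Q}\tr\bigl(Y_q\,b(\phi_q)\bigr)=0.
\end{equation}

\begin{lem}\label{lem:diag}
$\Sel(\gh)=0$.
\end{lem}
\begin{proof}
Let $b\in\Sel^*(\gh)$, and let $\phi$ be admissible. Apply \eqref{eq:first} with the single
element $\phi$ and $Y=U(\phi)$, to get $\tr(U(\phi)b(\phi))=0$. As in the last proof, $b$
vanishes on $\cN$ and so is zero. Now use \eqref{eq:Euler}.
\end{proof}

By Poitou--Tate duality, it follows that
\begin{equation}\label{eq:PT}
H^1(\Gamma,\gh(1))\twoheadrightarrow\bigoplus_{v\in S}\cL_v^\vee,\qquad
H^2(\Gamma,\gh(1))\hookrightarrow\bigoplus_{v\in S}H^2(F_v,\gh(1)).
\end{equation}

\subsection{An obstructed direction}
The same argument does not apply to $\Sel(\gp)$, because admissible elements have no
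invariants on $\gp$. The next lemma is the substitute. Let $\gp_\kappa$ be
$\gp\otimes k[\ve]$, with $g\in\cG$ acting by $(1+\ve\kappa(g))g$. It is induced from
$U_\kappa$.

\begin{lem}\label{lem:obstruct}
After enlarging $Q$, there is a direction $\kappa$, with the $Y_q$ not all zero, such that
no non-zero element of $\Sel(\gp)$ lifts to a class in $H^1(\cG,\gp_\kappa)$ that is de Rham
(Case I) or Fontaine--Laffaille (Case II) above $l$.
\end{lem}
\begin{proof}
Consider quadruples $(\phi,Y,\alpha,\beta)$, where $\phi$ is admissible, $Y\in\gh$ commutes
with $U(\phi)$, and $\alpha,\beta\in\cN$. Each defines a bilinear form
\[
B(y,z)=\langle Yy(\alpha),z(\beta)\rangle-\langle Yy(\beta),z(\alpha)\rangle
\]
on $\Sel(\gp)\times\Sel^*(\gp)$. We claim that every bilinear form is a sum of these. The
possible $Y$ span $\gh$. By Lemma~\ref{lem:image}, the evaluations at elements of $\cN$ span
\[
\bigoplus_\pm\Hom(\Sel(U_\pm),U_\pm)\oplus\Hom(\Sel^*(U_\pm),U_\pm(1)),
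\]
since their span is a $\Gamma$-submodule and restriction to $\cN$ is injective. Moreover
$\langle Ya,a'\rangle$ is not identically zero on any of the four products
$U_\pm\times U_\pm(1)$. By multilinearity we obtain all forms of rank one on each of the four
products $\Sel(U_\pm)\times\Sel^*(U_\pm)$, which proves the claim.

By \eqref{eq:Euler} we may choose a non-empty finite family of quadruples, with each $Y\ne0$,
whose forms have non-degenerate sum. For each of them put
$\gamma=\alpha\beta\alpha^{-1}\beta^{-1}$, and add two elements to $Q$, with
\[
(\phi_q,Y_q)=(\gamma\phi,Y)\quad\text{and}\quad(\phi,-Y).
\]
Put $Y_q=0$ for the original elements of $Q$, and let $\kappa$ be the resulting direction. Any
cocycle on $\Gamma$ with values in $\gh(1)$, $\gp$ or $\gp(1)$ takes the same value at
$\gamma\phi$ and at $\phi$. So the second sum in \eqref{eq:first} vanishes, and \eqref{eq:PT}
shows that $\kappa_v=0$ for all $v\in S$.

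Suppose that $y\in\Sel(\gp)$ has a lift $y+\ve y'$ as in the statement, so that
$dy'=-\kappa\cup y$. Let $z\in\Sel^*(\gp)$. Pair $\gp$ and $\gp(1)$ into $\gh(1)$ by the rule
$\tr(Y\{a,a'\})=\langle Ya,a'\rangle$. The class $y\cup z\in H^2(\Gamma,\gh(1))$ is locally
trivial, because its pairing with $Y\in H^0(F_v,\gh)$ is $\langle Yy_v,z_v\rangle$, and
$Yy_v\in\cL_v$. By \eqref{eq:PT} there is a cochain $s$ on $\Gamma$ with $ds=y\cup z$. Then
\[
\omega=y'\cup z-\kappa\cup s
\]
is a $2$-cocycle on $\cG$ with values in $k(1)$. We compute its terms in
Lemma~\ref{lem:recip}.

At $v\in S$, write $\kappa=dZ$ with $Z\in\gh$. The map $1+\ve Z$ trivialises $\gp_\kappa$ over
$F_v$, so $y'+Zy$ is a cocycle whose class lies in $\cL_v$. Since
$\omega=(y'+Zy)\cup z-d(Z\cup s)$, its invariant at $v$ is zero.

At $q$, the cochains $y$, $z$ and $s$ vanish on $\tau_q$. Comparing $y'(\tau_q\phi_q)$ with
$y'(\phi_q\tau_q)$ gives $(\phi_q-1)y'(\tau_q)=Y_qy(\phi_q)$. The term at $q$ is therefore
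\[
\bigl\langle(\phi_q-1)^{-1}Y_q\,y(\phi_q),\,z(\phi_q)\bigr\rangle-\tr\bigl(Y_q\,s(\phi_q)\bigr).
\]
The first summand cancels within each pair. From $s(gh)=s(g)+gs(h)-\{y(g),gz(h)\}$ we get
\[
s(\gamma\phi)-s(\phi)=s(\gamma)=s(\alpha\beta)-s(\beta\alpha)
=\{y(\beta),z(\alpha)\}-\{y(\alpha),z(\beta)\}.
\]
So each pair contributes $B(y,z)$. The sum of the chosen forms thus vanishes at $(y,z)$ for
every $z$, and $y=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
The ideal $\gb$ vanishes exactly when $H$ has a stable direct summand of rank one lifting the
trivial line. By Proposition~\ref{prop:family}(2) we may therefore enlarge $Q$. Let $\kappa$ be
as in Lemma~\ref{lem:obstruct}, and let $J\supset\gm^2$ be the kernel of the corresponding
surjection $R\to k[\ve]$. Choose regular parameters $t_0,\dots,t_r$ of $R$ with
$J=(t_0^2,t_1,\dots,t_r)$.

Suppose that $\gb\ne0$. Divide $\gb$ by the largest possible power of $t_r$ and reduce modulo
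$t_r$; then do the same with $t_{r-1},\dots,t_1$. This maps $\gb$ onto a non-zero ideal of the
discrete valuation ring $R/(t_1,\dots,t_r)$. Hence there is an $R$-linear surjection
$\gb\to R/J$, with kernel $\gb'$, say. Since $\gb\gc\subset J$, the quotient
\[
(H_0\oplus\gb H_1)\,/\,(JH_0\oplus\gb'H_1)
\]
is a $\cG_K$-module. It is an extension of $\psi/J$ by $U_R/J$, and it is non-split modulo $\ve$
because it is generated by the image of $H_0$. By Shapiro's lemma it defines a class in
$H^1(\cG,\gp_\kappa)$ with non-zero reduction $y$. This class satisfies the condition above $l$,
by Proposition~\ref{prop:family}(3) and the Artin--Rees lemma. Each $y(\tau_q)$ is fixed by
$\phi_q$ and so vanishes. Thus $y\in\Sel(\gp)$, contrary to the choice of $\kappa$.
\end{proof}

\section{Irreducibility for all primes}\label{sec:all}
\subsection{}
We can now prove the first of the three statements.

\begin{thm}\label{thm:all}
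If $F$ is totally real and $(\pi,\chi)$ is RAESDC on $\GL_n(\A_F)$ with $n\le5$, then
$r_\lambda(\pi)$ is irreducible for every $\lambda$.
\end{thm}

By Propositions \ref{prop:five} and \ref{prop:four}, it is enough to show that Case I does not
occur. Suppose that it does. We now use our freedom to choose $K_0$. Let $\zeta$ be a root of
unity of order $l^2$, and let $\varpi\in\cO$ satisfy $\varpi^2=\zeta-1$. For regular $g$, write
$D(g)$ for the product of the differences of its eigenvalues on $1\oplus U$.

\begin{lem}\label{lem:twist}
We may choose $K$, $S$, an integer $h$, a set $Q=\{q\}$ and a continuous character
$\xi:\cG_K\to\cO[[T]]^\times$ so that:
\begin{enumerate}
\item $\xi\equiv1\pmod T$, $\xi(cg^{-1}c)=\xi(g)$, and $\xi$ is unramified at $S$;
\item $D(\phi_q)$ divides $l^h$, and $\xi(\phi_q)\equiv\xi(\tau_q)\equiv1\pmod{l^{h+1}}$;
\item at $T=\varpi$, $\xi$ becomes a character $\xi_1$ of $\Gamma_K$ of order $l^2$.
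\end{enumerate}
\end{lem}
\begin{proof}
We first fix constants that do not depend on $K_0$. Let $F_1$ be the totally real field of
\S\ref{sec:setup} just before $K_0$ is chosen, so that $[K:F_1]\le8$. Let $w_K$ be the number of
roots of unity in $K$. As $[K:\Q]$ is bounded, there is $b$ such that $l^b\nmid2w_K[K:K_0]$ for
every choice of $K_0$.

The compact $l$-adic Lie group $U(G_{F_1})$ has semisimple Lie algebra, and finitely many open
subgroups of each index. So the closed commutator subgroup $U(G_{K^{\mathrm{ab}}})$ of $U(G_K)$ is
open, and belongs to a finite list. The cosets of open subgroups of index at most $l^b$ in the
groups on this list are finite in number, and each is Zariski dense in $\SO_4$. Choose $h$ so that
each contains a regular $g$ with $D(g)\mid l^h$. Then choose $a\ge2$ with
$(1+\varpi T)^{l^a}\equiv1\pmod{l^{h+1}}$.

There are imaginary quadratic fields having an ideal class of any given order, in which any given
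finite set of primes splits \cite{Yam}. Take $K_0$ with an ideal $\gd$ whose class has order
$l^{a+b}$. Write $\gd^{l^{a+b}}=(x)$ and $\beta=x/\bar x$, and put the primes below $\gd$ in $S$.

We claim that $\beta$ has no $l^b$th root in $K^{\mathrm{ab}}$. If it had, its Kummer class would be
inflated from an abelian group, so would be killed by every $\epsilon(g)-1$, and thus by $w_K$.
Taking norms, $\beta^{w_K[K:K_0]}$ would be an $l^b$th power in $K_0$. Then
$\gd^{2w_K[K:K_0]l^a}$ would be principal, contrary to the choice of $b$. We can therefore choose
$\phi_q\in G_{K^{\mathrm{ab}}}$ which moves $\beta^{1/l^b}$ and has $D(\phi_q)\mid l^h$. It is
admissible.

Choose surjections $\log_N:\F_{q_N}^\times\to\Z/l^N$, and let $h_K$ be the class number of $K$.
For an ideal $\mathfrak y$ prime to $q_N\bar q_N$, write $\mathfrak y^{h_K}=(y)$ and put
$\kappa_N(\mathfrak y)=w_K\log_N(y/\bar y)$. This is well defined, because $y/\bar y$ is a root of
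unity when $y$ is a unit. It is a ray class character modulo $q_N\bar q_N$, it changes sign under
$c$, and its values on inertia are divisible by $h_Kw_K$. On the other hand
\[
l^{a+b}\kappa_N(\gd)=h_Kw_K\log_N\beta,
\]
and $\log_N\beta\not\equiv0\pmod{l^b}$ for large $N$. Take the limit of the $\kappa_N$ and divide it
by a generator of its image. We obtain a surjection $\kappa_0:\cG_K\to\Z_l$ with
$\kappa_0(\tau_q)\in l^a\Z_l$. Modulo $l^a$ it is a character of $\Gamma_K$, so also
$\kappa_0(\phi_q)\in l^a\Z_l$. Put $\xi=(1+\varpi T)^{\kappa_0}$.
\end{proof}

Put $\Lambda_1=\cO[[T]]$, and map $\Lambda\to\Lambda_1$ and $R\to E[[T]]$ by
$1+u_{q,i}\mapsto\xi(\tau_q)$. By Theorem~\ref{thm:red}, $U_R$ is a representation over all of $R$.

\begin{lem}\label{lem:line}
$U_R\otimes_RE[[T]]\cong U\otimes\xi$.
\end{lem}
\begin{proof}
Let $V=(U_R\otimes_RE[[T]])\otimes\xi^{-1}$, and suppose that $V$ is the constant deformation modulo
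$T^j$. Modulo $T^{j+1}$ it is $(1+T^j\kappa)U$ for a cocycle $\kappa$. The class of $\kappa$ extends
to $\cG$, by \eqref{eq:pol} and Lemma~\ref{lem:extend}. It vanishes on $\tau_q$ by \eqref{eq:tau},
and it is de Rham above $l$. So it lies in $\Sel(\gh)$, which is zero. The lemma follows by
induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Consider the Hecke operators at the places $w\notin S$ of degree one with $\Frob_w$ regular,
together with the $x_{q,i}$. By \eqref{eq:P} and Lemma~\ref{lem:line}, they act on
$H_1\otimes_RE[[T]]$ through a character $\Theta$ with values in $\Lambda_1$, given by the
characteristic polynomials of $\xi^{-4}\oplus\xi U$. By Lemma~\ref{lem:twist}(2) we have
$\Theta(D)\equiv\pm D(\phi_q)\pmod{l^{h+1}}$, so $\Theta(D)$ divides $l^h$ in $\Lambda_1$.

So far $\Theta$ is known to occur in cohomology only formally near $T=0$, and we wish to
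specialise at $T=\varpi$. Let $\cM$ be the image of the $\Theta$-equivariant map
\[
\cH(\Lambda_1)\longrightarrow\varprojlim_j\cH(\Lambda_1/T^j)_\gn
=H\otimes_RE[[T]]\longrightarrow H_1\otimes_RE[[T]].
\]
It is a torsion-free $\Lambda_1$-module, and it is non-zero because $\cH(-)_\gn$ is exact.

We claim that $\cM$ is finitely generated. The ideal $\ga$ kills $\Lambda_1/l^{h+1}$, so
$\cH(\Lambda_1)/l^{h+1}$ embeds in $\cH(\cO/l^{h+1})[[T]]$. By \eqref{eq:D} the image of $D$ on
$\cH(\cO/l^{h+1})$ is finite, so its image on $\cH(\Lambda_1)/l^{h+1}$ is finitely generated over
$\Lambda_1$. There is therefore a finitely generated submodule $\cM_0\subset\cM$ with
\[
l^h\cM\subset\Theta(D)\cM\subset\cM_0+l^{h+1}\cM.
\]
Iterating, $l^h\cM\subset\cM_0+l^m\cM$ for every $m$. The image of $\cM$ modulo each $T^j$ is
bounded, by Proposition~\ref{prop:family}(1). So $l^h\cM$ lies in the closure of $\cM_0$ for the
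topology of coefficientwise convergence. As $\cM_0$ is compact, $l^h\cM\subset\cM_0$, which proves
the claim.

Suppose that the eigenvalues $\Theta|_{T=\varpi}$ at the places $w$ do not occur in
$H^4(X,\cV)\otimes E$. Then some polynomial $f$ in these operators kills $H^4(X,\cV)$, although
$\Theta(f)$ is non-zero at $\varpi$. By Lemma~\ref{lem:twist}(3), $\Lambda_1/(T-\varpi)$ is the
trivial $\Lambda$-module $\cO$. By \eqref{eq:D}, $fD$ kills $\cH(\cO)$. Hence
$fD\,\cH(\Lambda_1)\subset(T-\varpi)\cH(\Lambda_1)$, and so
\[
\Theta(fD)\,\cM\subset(T-\varpi)\cM.
\]
By Nakayama's lemma the localisation of $\cM$ at the prime $(T-\varpi)$ is zero. This is
impossible, since $\cM$ is non-zero and torsion-free.

The eigenvalues therefore belong to some $\sigma'$. Regular elements are dense in $\Gamma_K$, so
$r_{\sigma'}\cong\xi_1^{-4}\oplus\xi_1U$. Let $\Pi$ be the isobaric representation to which
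$r_{\sigma'}$ is attached. Comparing Satake parameters gives
\[
\Pi\boxplus\xi_1=(\pi_K\otimes\xi_1)\boxplus\xi_1^{-4}.
\]
As $\pi_K$ is cuspidal, this forces $\xi_1^5=1$. But $\xi_1$ has order $l^2$. So Case I does not
occur.
\end{proof}

\section{Residual irreducibility for all but finitely many primes}
\subsection{}
The residual statement needs no further work.

\begin{thm}\label{thm:res}
In the situation of Theorem~\ref{thm:all}, only finitely many of the $\rbar_\lambda(\pi)$ are
reducible.
\end{thm}
\begin{proof}
Otherwise some ultraproduct fibre is reducible, and Propositions \ref{prop:five} and
\ref{prop:four} put us in Case II. Theorem~\ref{thm:red} shows that $W=H/\ga H$ has a stable line.
So $r_\lambda|_{G_K}$ is reducible for almost all $\lambda$ in the sequence. But Case I does not
occur, so the monodromy group of $r_\lambda$ is $\SO_5$ or $\PGL_2$. Both are connected and act
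irreducibly, a contradiction.
\end{proof}

\section{Lie algebras}
\begin{thm}\label{thm:lie}
In the situation of Theorem~\ref{thm:all}, the Lie algebra $\mathfrak g_\lambda$ of the monodromy
group of $r_\lambda(\pi)$ is independent of $\lambda$. Its semisimple part is $0$,
$\mathfrak{sl}_2$, $\mathfrak{so}_4$ (only if $n=4$), or $\mathfrak{sp}_4=\mathfrak{so}_5$ (only if
$n\ge4$).
\end{thm}
\begin{proof}
In a semisimple compatible system, the rank and the semisimple rank of the monodromy group are
independent of $\lambda$, by theorems of Serre and Hui \cite[Theorem 3.19, Remark 3.22]{Hui1}. So
the dimension of the centre of $\mathfrak g_\lambda$ is constant. The semisimple part preserves a
form in at most five variables, and hence embeds in $\mathfrak{so}_5$. It is therefore one of the
four algebras listed, and is determined by its rank unless that rank is two.

If $n=5$, the algebra $\mathfrak{so}_4$ is excluded by Proposition~\ref{prop:five} and
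Theorem~\ref{thm:all}. If $n=4$ and $\mathfrak{sp}_4$ occurs for one $\lambda$, then we are in case
(2) of Proposition~\ref{prop:four}. The same results applied to $\pi_5$ then exclude
$\mathfrak{so}_4$ for every $\lambda$.
\end{proof}

\end{document}
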